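\documentclass[11pt]{article}

\title{Hyperbolic links of closed orbits force entropy\\ on almost every energy level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\A}{\mc{A}}
\newcommand{\E}{\mc{E}}
\newcommand{\Hs}{\mc{H}}
\newcommand{\gr}{\op{gr}}
\newcommand{\cs}{\op{cs}}
\newcommand{\cl}{\op{cl}}
\newcommand{\Tr}{\op{Tr}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
A periodic orbit of a surface diffeomorphism forces positive topological entropy if its complement in the mapping torus is hyperbolic. We prove an analogue for Hamiltonian systems with two degrees of freedom, with no cross section and no contact type hypothesis. If a link of closed orbits with hyperbolic complement persists through an interval of compact energy levels, then almost every one of these levels has positive entropy. Moreover, the levels with entropy at most $t$ have measure $O(\sqrt{t})$. The symplectic four-manifold and the topology of the levels are arbitrary, and for real analytic Hamiltonians no persistence needs to be assumed. The proof uses the Seiberg-Witten equations on large branched covers.
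\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

A link $L$ in a closed three-manifold $Y$ is {\em hyperbolic\/} if $Y\setminus L$ has a complete hyperbolic metric of finite volume. Suppose that $L$ consists of closed orbits of a nonsingular flow on $Y$. Must the flow have positive topological entropy? For a smooth flow this would imply that the number of closed orbits grows exponentially with the period \cite{katok,ls}.

If the flow has a global cross section, then the answer is yes, by Nielsen-Thurston theory; see e.g.\ \cite{kobayashi}. For general flows one does not expect such a statement, because plugs create closed orbits without changing where the other orbits go. Plugs also exist in the volume-preserving category \cite{kuperberg}.

The question is of particular interest for Hamiltonian flows with two degrees of freedom, where a positive answer turns the knot type of one periodic solution into a criterion for chaos. Fomenko and Nguyen \cite{fn} showed that the critical circles of a Bott integrable system on $S^3$ form graph links, which are never hyperbolic. For Reeb flows, Alves and Pirnapasov \cite{ap} used contact homology in link complements to construct transverse links which force entropy. In a related direction, Colin, Dehornoy and Rechtman \cite{cdr} proved that a nondegenerate Reeb flow has positive entropy unless $Y$ is a graph manifold. See \cite{force} for more recent results of this kind, building on work of Cristofaro-Gardiner and Edtmair.

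An energy level need not have contact type, and then much less is known. A single smooth level in dimension four may have no closed orbit at all \cite{seifert}. On the other hand, by Hofer-Zehnder \cite{hz} and Struwe \cite{struwe}, almost every compact level in $\R^{2n}$ has a closed orbit, and Prasad \cite{prasad} showed that in $\R^4$ there are at least two. This suggests asking the following: {\em Do knotted closed orbits force entropy on almost every energy level?\/}

In this paper we answer this question affirmatively for hyperbolic links which persist as the energy varies. The result applies to every symplectic four-manifold and every type of compact level, including the three-spheres and unit tangent bundles that arise in mechanics. For example, if a level diffeomorphic to $S^3$ contains a nondegenerate closed orbit tied in a figure eight knot, then almost every nearby level has positive entropy.

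The proof has three ingredients. First, we lift the flows to a closed hyperbolic manifold branched over the link; the lifted vector fields still preserve volume, but are only Lipschitz. Second, we show that in all finite covers of this manifold, the Thurston norm is controlled by the speed at which orbits cross cohomology classes. This uses Taubes's perturbation of the Seiberg-Witten equations \cite{tw,terg} together with a version of Struwe's monotonicity argument, and the estimates are uniform in the cover. Third, if the entropy is small, then a random construction produces a class of large Thurston norm which every orbit crosses slowly.

\section{Statement of the results}
\label{sec:statement}

Throughout, $Y$ is a closed connected oriented three-manifold.

\begin{definition}
\label{def:monotone}
A {\em monotone family\/} on $Y$ consists of closed $2$-forms $\omega_s$ and $1$-forms $\lambda_s$, for $s$ in an interval $I$, such that
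\[
\partial_s\omega_s=d\lambda_s,\qquad \lambda_s\wedge\omega_s>0.
\]
It is {\em smooth\/} if the forms are smooth on $I\times Y$. It is {\em Lipschitz\/} if $s\mapsto(\omega_s,\lambda_s)$ is a smooth map into the Banach space of Lipschitz forms. Let $X_s$ denote the vector field with $\omega_s(X_s,\cdot)=0$ and $\lambda_s(X_s)=1$, and let $h(s)$ denote the topological entropy of its flow.
\end{definition}

Let $H$ be a smooth function on a symplectic four-manifold $(M,\Omega)$, and let $Y$ be a compact component of a regular level. A neighborhood of $Y$ can be identified with $I\times Y$ so that $H=s$. Writing $\Omega=\omega_s+ds\wedge\lambda_s$ gives a smooth monotone family, and $X_s$ is the Hamiltonian vector field up to sign.

\begin{theorem}
\label{thm:main}
Consider a smooth monotone family on $Y$ over an open interval $I$. Let $\{L_s\}_{s\in I}$ be a smooth isotopy of hyperbolic links such that $L_s$ consists of closed orbits of $X_s$. Then for each compact interval $J\subset I$ there is a constant $C$ such that
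\begin{equation}
\label{eqn:main}
\op{Leb}\{s\in J\mid h(s)\le t\}\le C\sqrt{t}
\end{equation}
for all $t>0$. In particular, $h(s)>0$ for almost every $s\in I$.
\end{theorem}

Call a simple closed orbit {\em nondegenerate\/} if $1$ is not an eigenvalue of its linearized return map. No condition is imposed on its iterates.

\begin{corollary}
\label{cor:ham}
Let $H$ be a smooth function on a symplectic four-manifold $(M,\Omega)$. For almost every $c\in\R$, the following hold for each compact component $Y$ of $H^{-1}(c)$.
\begin{description}
\item{(a)} If $Y$ contains a hyperbolic link of nondegenerate closed orbits, then the flow on $Y$ has positive entropy.
\item{(b)} If $\Omega$ and $H$ are real analytic, and if $Y$ contains any hyperbolic link of closed orbits, then the flow on $Y$ has positive entropy.
\end{description}
\end{corollary}

\begin{proof}
Say that a closed orbit {\em persists\/} if it belongs to a smooth family of closed orbits parametrized by the energy. The compact regular level components which contain a hyperbolic link of persistent orbits fill an open subset of $M$. This subset is covered by countably many neighborhoods to which Theorem~\ref{thm:main} applies. Nondegenerate orbits persist by the implicit function theorem, which gives (a).

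In case (b), the simple closed orbits are the fixed points of countably many analytic local return maps. Each fixed point set is a countable union of analytic submanifolds. By Sard's theorem, almost every $c$ is a regular value of $H$ on all of these submanifolds, and then every closed orbit of energy $c$ persists.
\end{proof}

Recall that a {\em stable Hamiltonian structure\/} is a pair $(\lambda,\omega)$ with $d\omega=0$, $\lambda\wedge\omega>0$, and $\ker\omega\subset\ker d\lambda$. Contact forms are examples. For small $s$ the forms $\omega+s\,d\lambda$ give a monotone family in which $X_s$ is independent of $s$. So we also obtain:

\begin{corollary}
If the flow of a stable Hamiltonian structure has a hyperbolic link of closed orbits, degenerate or not, then it has positive entropy.
\end{corollary}

\begin{remark}
We do not know whether Corollary~\ref{cor:ham}(b) holds for all smooth $H$. The difficulty is that a positive measure set of levels might contain closed orbits which do not persist.
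\end{remark}

We now state the inequality behind Theorem~\ref{thm:main}. Let $Y'\to Y$ be a connected finite cover, and let $\eta\in H^1(Y';\Z)$ be represented by a closed $1$-form $\zeta$. Write $x(\eta)$ for the Thurston norm \cite{thurston}. Given a monotone family on $Y$, lift it to $Y'$ and define
\[
N_s(\eta)=\max_\mu\left|\int\zeta(X_s)\,d\mu\right|,
\]
where $\mu$ ranges over the $X_s$-invariant probability measures on $Y'$.

\begin{theorem}
\label{thm:norm}
(proved in \S\ref{sec:norm})
Suppose $Y$ is hyperbolic. Consider a Lipschitz monotone family over an open interval $I$, and let $J\subset I$ be a compact interval. There is a constant $C$ such that for every connected cover $Y'$ of finite degree $n$ and every nonzero $\eta\in H^1(Y';\Z)$,
\begin{equation}
\label{eqn:norm}
\int_J\frac{x(\eta)}{N_s(\eta)}\,ds\le Cn.
\end{equation}
\end{theorem}

We will use the following facts about a closed hyperbolic three-manifold $Y$.
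\begin{description}
\item{(Largeness)}
A finite index subgroup of $\pi_1(Y)$ surjects onto the free group $F_2$ \cite{haken}.
\item{(Multiplicativity)}
Pulling back to a cover of degree $n$ multiplies the Thurston norm by $n$ \cite[Cor.\ 6.13]{gabai}.
\item{(Detection)}
Given $\eta\neq0$ in $H^1(Y;\Z)$, there is a finite cover with $b_1\ge2$, and a spin-c structure $\mathfrak{s}$ on it, such that $\mathfrak{s}$ and its conjugate have odd Seiberg-Witten invariants, and
\[
|\langle c_1(\mathfrak{s})\cup\theta\rangle|\le x(\theta)
\]
for all classes $\theta$ in $H^1$ of the cover, with equality for the pullback of $\eta$.
\end{description}
Here the angle brackets denote evaluation on the fundamental class. To obtain Detection, pass to a cover in which $\eta$ lies in the closure of a fibered cone \cite{criteria,haken}, and take the spin-c structure of a fibration in that cone. Its first Chern class computes the norm on the cone \cite{thurston}, and its invariant is $\pm1$; see \cite{mt,fv}. This use of virtual fibering is taken from Friedl-Vidussi \cite{fv}.

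\section{Proof of the forcing theorem}
\label{sec:forcing}

Assuming Theorem~\ref{thm:norm}, we now prove Theorem~\ref{thm:main}.

\begin{lemma}
\label{lem:branched}
In the setting of Theorem~\ref{thm:main}, there is a closed hyperbolic manifold with a Lipschitz monotone family over a neighborhood of $J$, whose entropy at $s$ is at most a constant times $h(s)$.
\end{lemma}

\begin{proof}
We may pull back the family by an isotopy of $Y$. This adds to $\lambda_s$ a contraction of $\omega_s$, so it preserves monotonicity and conjugates the flows. We can thus arrange that $L_s=L$ is fixed. Using Moser's method on transverse disks, we can further arrange that near each component of $L$ there are coordinates $(u,y_1,y_2)\in(\R/\Z)\times D^2$ in which
\[
\omega_s=dy_1\wedge dy_2+dF_s\wedge du.
\]
Here $F_s$ and $dF_s$ vanish on the core, and we parametrize the core so that $\lambda_s$ restricts to $c_s\,du$ on it, with $c_s>0$ constant. Since $d\lambda_s=\partial_s\omega_s$, we have
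\[
\lambda_s=(c_s+\partial_sF_s)\,du+dg_s,
\]
where $g_s$ vanishes on the core.

Let $(\rho,\theta)$ be polar coordinates on $D^2$, and let $\chi$ be a cutoff function of $\rho/\delta$ equal to $1$ near the core. The functions $g_s$, $X_sg_s$ and $X_s\rho$ are all $O(\rho)$, so $X_s(\chi g_s)=O(\delta)$. For small $\delta$ we may therefore replace $\lambda_s$ by $\lambda_s-d(\chi g_s)$. This changes the speed of the flow, and hence the entropy, by a bounded factor. So assume that $g_s=0$ near the core.

Fix disjoint horoball neighborhoods of the cusps of $Y\setminus L$. By residual finiteness, there is a finite regular cover in which every essential loop on a cusp torus has length greater than $2\pi$. Fill each cusp of this cover along the slope lying over the meridian. The resulting closed manifold $\widehat{Y}$ is negatively curved by the Gromov-Thurston $2\pi$ theorem \cite{bh}, and so it is hyperbolic by geometrization.

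The covering extends to a map $p:\widehat{Y}\to Y$. Near each new core we choose coordinates in which
\[
p(u,\rho,\theta)=\left(bu,\;\rho/\sqrt{k},\;k\theta+2\pi au\right)
\]
for integers $a$ and $b,k>0$. Then
\[
p^*(dy_1\wedge dy_2)=dy_1\wedge dy_2+d(\pi a\rho^2/k)\wedge du
\]
is smooth. The map $p$ is homogeneous of degree one in the disk variables, and $F_s$ vanishes to second order on the core. Hence $F_s\circ p$ has bounded second derivatives, as do its derivatives in $s$. Thus $(p^*\omega_s,p^*\lambda_s)$ is a Lipschitz monotone family. Its flows cover the flows on $Y$, and $p$ is finite-to-one, so the entropies agree \cite[Thm.\ 17]{bowen}.
\end{proof}

By Lemma~\ref{lem:branched} and Largeness, it is enough to prove \eqref{eqn:main} for a Lipschitz monotone family on a closed hyperbolic $Y$ with a surjection $\pi_1(Y)\to F_2$. Realize this surjection by a map from $Y$ to the wedge $G$ of two circles. A connected cover $G'\to G$ of degree $n$ has $n$ vertices and $2n$ edges, and pulls back to a connected cover $Y'\to Y$. An integer $1$-cochain $\xi$ on $G'$ determines a class $\eta_\xi\in H^1(Y';\Z)$.

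The next lemma is a discrete form of the comparison between the Thurston norm and least area; compare \cite{bd}.

\begin{lemma}
\label{lem:support}
There is a constant $C$, independent of the cover, such that every $\xi$ is cohomologous to an integer cochain supported on at most $Cx(\eta_\xi)$ edges.
\end{lemma}

\begin{proof}
Take a norm minimizing surface dual to $\eta_\xi$. Spheres and tori are nullhomologous, so we can assume that each component has genus $g\ge2$. Triangulate each component with $4g-2\le3(2g-2)$ triangles, and straighten them. We obtain a $2$-cycle $\Sigma$ dual to $\eta_\xi$ with area at most $3\pi x(\eta_\xi)$.

Choose a piecewise smooth map $\sigma:G\to Y$ whose composition with $Y\to G$ is homotopic to the identity. Choose diffeomorphisms $\phi_w$ of $Y$, depending smoothly on $w$ in a closed Euclidean ball, such that $\phi_0$ is the identity and $w\mapsto\phi_w(y)$ is a submersion for each $y$. The map $\phi_w\circ\sigma$ lifts to $G'\to Y'$. Intersections of this lift with $\Sigma$ correspond to intersections of $\phi_w\circ\sigma$ with the projection of $\Sigma$ to $Y$. By the coarea formula, their number is on average at most a constant times the area of $\Sigma$. For generic $w$, the signed intersection numbers of the edges form a cochain cohomologous to $\xi$.
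\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
The function $h$ is Borel, so it suffices to bound the measure of a compact set $K\subset J$ on which $h\le t$. The combined flow on $K\times Y$ has entropy at most $t$, again by \cite[Thm.\ 17]{bowen}.

Lift $Y\to G$ to the universal covers, and round each image point to a nearest vertex of the tree, equivariantly. An orbit segment then determines a reduced word in $F_2$, namely the one joining the vertices of its endpoints. Let $W_\ell$ be the set of words obtained from segments of duration $\ell$ with $s\in K$. Segments which stay close together give words which agree up to left and right multiplication by bounded words. So for large $\ell$ we have $|W_\ell|\le e^{2t\ell}$. Also each word in $W_\ell$ has length at most $C_1\ell$, with $C_1$ independent of $K$ and $t$.

Choose a finite cover $G'$ of girth greater than $C_1\ell$, and let $n$ be its degree. Choose the values of $\xi$ on the $2n$ edges independently and uniformly from $\{-1,0,1\}$. Put $\epsilon=\sqrt{6C_1t}$. For each vertex of $G'$ and each word in $W_\ell$, call the resulting path {\em bad\/} if the sum of $\xi$ along it exceeds $\epsilon\ell$ in absolute value. The edges of the path are distinct, so by Hoeffding's inequality it is bad with probability at most $P=2e^{-3t\ell}$.

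Each path shares an edge with at most $D=2C_1^2\ell^2|W_\ell|$ others. If $\ell$ is large then $(1-2P)^D\ge1/2$ and $(1-2P)^{|W_\ell|}\ge1/2$. By the Lov\'asz local lemma \cite[Lem.\ 5.1.1]{as}, the probability that no path is bad is at least
\[
(1-2P)^{n|W_\ell|}\ge2^{-n}.
\]
On the other hand, reducing modulo $3$ shows that the probability that $\xi$ is cohomologous to a cochain supported on at most $n/20$ edges is at most
\[
3^{-2n}\cdot3^n\sum_{i\le n/20}\binom{2n}{i}2^i\le3^{-n}(80e)^{n/20}<2^{-n}.
\]

Thus some $\xi$ has no bad path, and by Lemma~\ref{lem:support} has $x(\eta_\xi)\ge n/C$. Cutting long orbits into segments of duration $\ell$ shows that $N_s(\eta_\xi)\le\epsilon$ for all $s\in K$. Now \eqref{eqn:norm} gives $\op{Leb}(K)\le C\epsilon$, which proves \eqref{eqn:main}.
\end{proof}

\section{Proof of the norm inequality}
\label{sec:norm}

We now prove Theorem~\ref{thm:norm}, except for two lemmas which are deferred to \S\ref{sec:grading} and \S\ref{sec:loop}. After subdividing $J$ and rescaling $s$, we can assume that $J=[-1,1]$ and $[-3,3]\subset I$.

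We first smooth the family. Let $S_\delta$ be the operator on forms which averages the pullbacks $\phi_w^*$, with $\phi_w$ as in the proof of Lemma~\ref{lem:support}, against a bump function supported where $|w|\le\delta$. It is a smoothing operator which commutes with $d$, and on closed forms $S_\delta-1=dA_\delta$. Both $S_\delta$ and $A_\delta$ are uniformly bounded on Lipschitz forms, and $A_\delta$ has norm $O(\delta)$ on continuous forms. Let $\varphi(s)\in[0,1]$ be a smooth function equal to $0$ for $|s|\le1$ and to $1$ for $|s|\ge2$. For a fixed small $\delta$, the forms
\[
(1-\varphi)\omega_s+\varphi S_\delta\omega_s,\qquad(1-\varphi)\lambda_s+\varphi S_\delta\lambda_s+\varphi'A_\delta\omega_s
\]
give a Lipschitz monotone family which is unchanged over $J$ and smooth for $|s|\ge2$.

Applying $S_{1/j}$ to this family, for large $j$, gives smooth monotone families which converge uniformly. They are bounded in $C^1(Y)$ for all $s\in[-3,3]$, and in $C^\infty(Y)$ for $|s|\ge2$. Weak limits of invariant measures are invariant, so their seminorms satisfy $\limsup_jN^j_s(\eta)\le N_s(\eta)$ on $J$. By Fatou's lemma, it is enough to prove \eqref{eqn:norm} for these smooth families with a constant independent of $j$. We drop $j$ from the notation.

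Fix a metric on $Y$, and let $v_s=*\omega_s$, identifying vectors with $1$-forms. We work on a finite cover $Y'$, whose volume we denote by $V$. {\em In this section and the next, $C$, $c$ and $r_0$ denote positive constants independent of $j$, the cover, the spin-c structure, and the parameters $r$ and $s$.}

Fix a spin-c structure $\mathfrak{s}$ on $Y'$, with the convention $\cl(e_1)\cl(e_2)\cl(e_3)=1$ for Clifford multiplication as in \cite{km}. A {\em configuration\/} is a pair $z=(B,\Psi)$, where $B=B_0+ia$ is a spin-c connection and $\Psi$ is a spinor. Write the curvature of the determinant line as $2if$. Then $f=f_0+da$ and $[f]=-\pi c_1(\mathfrak{s})$. Define a $1$-form $q(\Psi)$ by $\langle q(\Psi),\zeta\rangle=\frac12\langle i\cl(\zeta)\Psi,\Psi\rangle$, so that $|q(\Psi)|=\frac12|\Psi|^2$. Put
\[
\cs(B)=\frac12\int a\wedge(f+f_0),\qquad\Phi(z)=\cs(B)+\frac12\int\langle D_B\Psi,\Psi\rangle.
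\]
For $r\ge1$, with $\beta_s=\int_0^s\lambda_\sigma\,d\sigma$, define the {\em action\/}
\[
\A_{r,s}(z)=\frac{\Phi(z)}{r}-\int a\wedge\omega_0-\int\beta_s\wedge f.
\]
Its critical points, which we call {\em solutions\/}, satisfy the Seiberg-Witten equations
\begin{equation}
\label{eqn:sw}
*f=rv_s-q(\Psi),\qquad D_B\Psi=0.
\end{equation}
For fixed $z$ we have
\begin{equation}
\label{eqn:partials}
\partial_r\A=-\Phi/r^2,\qquad\partial_s\A=-\int\lambda_s\wedge f.
\end{equation}
Given a solution, write $\psi=r^{-1/2}\Psi$ and $v=v_s$, and define its {\em energy\/} by
\[
\E=\int\mathfrak{e},\qquad\mathfrak{e}=\tfrac12|\nabla\psi|^2+r|v-q(\psi)|^2.
\]

\begin{lemma}
\label{lem:energy}
Solutions have the following properties.
\begin{description}
\item{(a)} $|\psi|\le C$, $|f|\le Cr$, and $\int\lambda_s\wedge f\ge c\E-CV$.
\item{(b)} Fix $j$, the cover, and $s$. Suppose that a sequence of solutions with $r\to\infty$ has bounded energy, and that $\mathfrak{e}$ converges weakly to a measure $\mu$. Then for each smooth $1$-form $\zeta$,
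\[
\lim\int\zeta\wedge f=\int\frac{\langle\zeta,v\rangle}{|v|^2}\,d\mu+\mc{K}(\zeta),
\]
where $\mc{K}(\zeta)$ depends neither on the sequence nor on $\mathfrak{s}$.
\end{description}
\end{lemma}

\begin{proof}
Let $b=*f=r(v-q(\psi))$, and let $\op{sc}$ denote the scalar curvature. The Weitzenb\"ock formula reads $D_B^2=\nabla^*\nabla+\op{sc}/4-i\cl(b)$. Pairing it with $\psi$ gives
\begin{equation}
\label{eqn:weitz}
\langle b,v\rangle=\mathfrak{e}+\tfrac14d^*d|\psi|^2+\tfrac18\op{sc}|\psi|^2.
\end{equation}
At a maximum of $|\psi|$ this yields $|\psi|\le C$, and so $|f|\le Cr$.

Define $T(y,y')=\op{Re}\langle\cl(y)\nabla_{y'}\psi,\psi\rangle$. For a vector field $w$ we have $\int\langle D_B\nabla_w\psi,\psi\rangle=0$. Commute $D_B$ with $\nabla_w$ and take the real part. The Riemannian curvature contributes a multiple of $\cl(\op{Ric}w)$, which is skew-adjoint and drops out. What remains is
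\[
\int\Big(\sum_iT(e_i,\nabla_{e_i}w)+2f(q(\psi),w)\Big)=0.
\]
Since $v-q(\psi)$ is parallel to $b$, we have $f(q(\psi),w)=-\langle b,w\times v\rangle$. Now write $\zeta=\chi v+w\times v$, with $\chi=\langle\zeta,v\rangle/|v|^2$ and $w=v\times\zeta/|v|^2$. Together with \eqref{eqn:weitz}, we get
\begin{equation}
\label{eqn:pairing}
\int\zeta\wedge f=\int\chi\mathfrak{e}+\int\Big(\tfrac14\langle d\chi,d|\psi|^2\rangle+\tfrac18\op{sc}\chi|\psi|^2+\tfrac12\sum_iT(e_i,\nabla_{e_i}w)\Big).
\end{equation}
For $\zeta=\lambda_s$ we have $\chi\ge c$, and the last integral is bounded by $C(\sqrt{\E V}+V)$. This uses only the $C^1$ bounds on the family, and proves (a).

For (b), we claim that $T=\mc{T}(q)\nabla q$, where $q=q(\psi)$ and $\mc{T}(q)$ is a universal linear map, bounded in $q$ and continuous for $q\neq0$. Indeed, where $\psi\neq0$, the derivative $\nabla q$ determines $\nabla\psi$ up to adding $i\alpha\otimes\psi$ for a real $1$-form $\alpha$. The Dirac equation then determines $\alpha$, because $\cl(\alpha)\psi=0$ implies $\alpha=0$. The resulting expression for $T$ is gauge invariant and homogeneous of degree zero in $q$. Where $\psi=0$, both $T$ and $\nabla q$ vanish. This proves the claim.

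Along our sequence, $q\to v$ strongly in $L^2$ and $\nabla q\to\nabla v$ weakly in $L^2$. Hence $|\psi|^2\to2|v|$ in $L^2$, and $T\to\mc{T}(v)\nabla v$ as distributions. So the last integral in \eqref{eqn:pairing} has a limit depending only on $\zeta$, $v$ and the metric.
\end{proof}

The {\em extended Hessian\/} at a configuration $z$ acts on triples $(a,\phi,\Xi)$ consisting of a $1$-form, a function and a spinor. It is the real self-adjoint operator $\Hs_z=\mc{D}_B+\mc{V}_\Psi$, where
\[
\mc{D}_B=\mc{D}^0\oplus D_B,\qquad\mc{D}^0(a,\phi)=(*da+d\phi,\;d^*a),
\]
and $\mc{V}_\Psi$ is the sum of the bundle map $(a,\phi)\mapsto i(\cl(a)-\phi)\Psi$ and its adjoint. Let $\gr(z)$ be the spectral flow from $\Hs_{(B_0,0)}$ to $\Hs_z$, with zero counted as a positive eigenvalue. We say that a solution {\em has degree $k$\/} if $|\gr(z)-k|\le\dim\ker\Hs_z$.

\begin{lemma}
\label{lem:grading}
(proved in \S\ref{sec:grading})
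There is a universal constant $\kappa\neq0$ with the following property. Given $j$, $Y'$, $\mathfrak{s}$ and $B_0$, there is a number $\Theta_0$ such that every solution with $r\ge r_0$ and $2\le|s|\le3$ satisfies
\[
|\gr(z)-\kappa\Phi(z)-\Theta_0|+\dim\ker\Hs_z\le Cr^{1/2}(\E+V).
\]
\end{lemma}

Given $\Lambda>0$ and $R>r_0\ge\Lambda^2$, let $\Gamma$ be the boundary of the region
\[
\left\{(r,s)\;\big|\;r_0\le r\le R,\ |s|\le2+\Lambda r^{-1/2}\right\}.
\]
It consists of two {\em sides\/}, the {\em top\/} where $r=R$, and the {\em bottom\/} where $r=r_0$. Parametrize $\Gamma$ by a variable $\tau$ so that $s$ increases along the sides and the top.

\begin{lemma}
\label{lem:loop}
(proved in \S\ref{sec:loop})
Suppose that $b_1(Y')\ge2$, that $c_1(\mathfrak{s})$ is not torsion, that $\mathfrak{s}$ has odd Seiberg-Witten invariant, and that $[f_0]\neq r[\omega_0]$ for $r\ge r_0$. Then there is an integer $k$ with the following property. If $m$ is a bounded measurable function on $\Gamma$, and if $\partial_\tau\A(z)\le m(\tau)$ for every solution $z$ of degree $k$ at every $\tau$, then $\int_\Gamma m\,d\tau\ge0$.
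\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:norm}.]
Passing to a further cover does not change $N_s(\eta)$, and multiplies $x(\eta)$ and $n$ by the same factor. So we can assume that $Y'$ carries a spin-c structure $\mathfrak{s}$ as in Detection. Since $x(\eta)>0$, the class $c_1(\mathfrak{s})$ is not torsion.

If $[\omega_0]=0$, then the last hypothesis of Lemma~\ref{lem:loop} is immediate. Otherwise fix an integral class $\theta$ on $Y$ with $\langle\theta\cup[\omega_0]\rangle\neq0$. If $[f_0]=r[\omega_0]$ on $Y'$, then pairing with the pullback of $\theta$ and dividing by $n$ gives $r|\langle\theta\cup[\omega_0]\rangle|\le\pi x(\theta)$. So the hypothesis holds once $r_0$ is large, independently of the cover.

Let $k$ be given by Lemma~\ref{lem:loop}. Adding a constant to $\Phi$ changes $\partial_\tau\A$ by a function with integral zero over $\Gamma$. Thus by Lemma~\ref{lem:grading} we can assume that
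\[
|\Phi|\le Cr^{1/2}(\E+V)
\]
for solutions of degree $k$ on the sides. Use $\tau=\pm r$ as the parameter there, so that $ds/d\tau=\frac12\Lambda r^{-3/2}$. By \eqref{eqn:partials} and Lemma~\ref{lem:energy}(a),
\[
\partial_\tau\A\le r^{-3/2}\left(C(\E+V)-\tfrac12\Lambda(c\E-CV)\right).
\]
Fix $\Lambda$ so large that the coefficient of $\E$ is negative, and then fix $r_0\ge\Lambda^2$. Then $\partial_\tau\A\le CVr^{-3/2}$ on the sides. The integral of this bound is at most $CV$, independently of $R$.

On the bottom, $\partial_\tau\A\le CV$ because $|f|\le Cr_0$. On the top, $\partial_\tau\A\le CV-c\E_+(R,s)$, where $\E_+(R,s)$ denotes the least energy of a solution at $(R,s)$. Solutions exist there because the invariant is odd. Lemma~\ref{lem:loop} now gives
\[
\int_J\E_+(R,s)\,ds\le CV.
\]
The same holds for the least energy $\E_-$ in the conjugate spin-c structure. Let $\E_\infty(s)$ be the lower limit of $\E_++\E_-$ as $R\to\infty$ through the integers. By Fatou's lemma, $\int_J\E_\infty\le CV$.

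Fix $s$ with $\E_\infty(s)<\infty$. Take solutions realizing the lower limit, whose energy densities converge to measures $\mu_+$ and $\mu_-$. Set
\[
\nu=\lambda_s(v)\,|v|^{-2}(\mu_+-\mu_-).
\]
By Lemma~\ref{lem:energy}(b), every closed $1$-form $\zeta$ satisfies
\[
\int\zeta(X_s)\,d\nu=-2\pi\langle[\zeta]\cup c_1(\mathfrak{s})\rangle.
\]
Taking $\zeta$ exact shows that the signed measure $\nu$ is invariant. Hence so are its positive and negative parts. Taking $[\zeta]=\eta$ then gives
\[
2\pi x(\eta)\le C\E_\infty(s)N_s(\eta).
\]
Divide by $N_s(\eta)$ and integrate over $J$ to obtain \eqref{eqn:norm}.
\end{proof}

\begin{remark}
Higher derivatives of the forms enter only through Lemma~\ref{lem:grading}, which is used only on the sides of $\Gamma$. This is why the inequality survives the loss of regularity along the branch locus.
\end{remark}

\section{Proof of the grading lemma}
\label{sec:grading}

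Estimates comparing spectral flow with the Chern-Simons functional are due to Taubes \cite{tw}; for the use of eta invariants see \cite{cs}. We need an error term which is linear in the energy and the volume. To get it, we compare a solution with a reference configuration which it resembles outside of a small set.

\begin{proof}[Proof of Lemma~\ref{lem:grading}.]
Multiply the metric by $r$, and replace $\Psi$ by $\psi$. This multiplies the extended Hessian by $r^{-1/2}$, and does not change $\gr$ or $\cs$. All norms, distances and operators below refer to the rescaled metric. The equations become $*f=v-q(\psi)$ and $D_B\psi=0$, with $v$ rescaled so as to keep its length. By Lemma~\ref{lem:energy}(a) and elliptic regularity on unit balls, all covariant derivatives of $f$ and $\psi$ are uniformly bounded. We call a configuration with this property {\em bounded\/}. Put $N=r^{1/2}(\E+V)$. Then
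\begin{equation}
\label{eqn:rescaled}
\int\left(|\nabla\psi|^2+|f|^2+r^{-1}\right)\le CN.
\end{equation}

{\em Step 1: The spectral gap.\/} We have $\mc{V}_\psi^2=|\psi|^2$. In the anticommutator of $\mc{V}_\psi$ and $\mc{D}_B$ the first order terms cancel, because $\cl(da)=-\cl(*da)$. Consequently, for any configuration,
\begin{equation}
\label{eqn:gap}
\|\Hs_z\xi\|^2\ge\int\left(|\psi|^2-C|\nabla\psi|\right)|\xi|^2.
\end{equation}
Fix $c_0>0$ with $|v|\ge4c_0^2$. Suppose that $z$ is bounded, and that the coefficient in \eqref{eqn:gap} is at least $4c_0^2$ outside of a set $Z$. Then a normalized eigenvector with eigenvalue in $[-c_0,c_0]$ has $\int_Z|\xi|^2\ge c$. By elliptic regularity, the kernel of the corresponding spectral projection is uniformly bounded. Hence
\begin{equation}
\label{eqn:count}
\#\left\{\mbox{eigenvalues of $\Hs_z$ in $[-c_0,c_0]$}\right\}\le C\op{vol}(Z).
\end{equation}

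{\em Step 2: The reference configuration.\/} On $Y$, fix a smooth family of vector fields uniformly close to $v_s$, independent of $j$. It is $q(\psi_s')$ for a smooth family of spinors $\psi_s'$ in some spin-c structure. Fix a connection $B_*$ in this spin-c structure. Let $\psi_*$ be the spinor with $q(\psi_*)=v_s$ and $\langle\psi_*,\psi_s'\rangle>0$, and let $z_*$ be the pullback of $(B_*,\psi_*)$ to $Y'$.

For all $s\in[-3,3]$ we have $|\nabla\psi_*|\le Cr^{-1/2}$, and the curvature satisfies $|f_*|\le C/r$. By \eqref{eqn:gap}, $\Hs_{z_*}$ has no spectrum in $[-c_0,c_0]$ when $r\ge r_0$. So $\gr(z_*)$ is independent of $(r,s)$. When $|s|\ge2$, the configuration $z_*$ is bounded.

{\em Step 3: Cutting off.\/} Given our solution $z$ and a small constant $\epsilon>0$, let $Z=\{|\nabla\psi|+|f|\ge\epsilon\}$, and let $Z_\rho$ be its $\rho$-neighborhood. By boundedness and \eqref{eqn:rescaled}, $Z$ is covered by at most $CN$ unit balls. Therefore
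\begin{equation}
\label{eqn:nbhd}
\op{vol}(Z_\rho)\le CN(1+\rho)^3\qquad\mbox{for }\rho\le\sqrt{r}.
\end{equation}
By \eqref{eqn:count}, $\Hs_z$ has at most $CN$ eigenvalues in $[-c_0,c_0]$. In particular $\dim\ker\Hs_z\le CN$.

Outside of $Z$, there is a unique identification of the two spin-c structures for which $\langle\psi,\psi_*\rangle>0$. Under it, $\psi$ is a smooth function of $q(\psi)$ and $\psi_*$. Writing $B=B_*+ia'$, we deduce that
\[
|\psi-\psi_*|\le C|f|,\qquad|a'|\le C\left(|\nabla\psi|+r^{-1/2}\right).
\]
Let $\chi$ be a cutoff function with bounded derivatives, equal to $0$ on $Z_1$ and to $1$ outside of $Z_3$. Define
\[
z_1=(B_1,\psi_1)=\left(B-i\chi a',\;\psi-\chi(\psi-\psi_*)\right).
\]
This is a bounded configuration which is isomorphic to $z_*$ outside of $Z_3$. If $\epsilon$ is small and $r_0$ is large, then $\|\Hs_{z_1}-\Hs_z\|<c_0$, and so
\[
|\gr(z_1)-\gr(z)|\le CN.
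\]
Also $\cs(B)-\cs(B_1)=\frac12\int\chi a'\wedge(2f-d(\chi a'))$ and $da'=f-f_*$. Hence by \eqref{eqn:rescaled},
\[
|\cs(B)-\cs(B_1)|\le CN.
\]

{\em Step 4: A formula for the grading.\/} Let $g(y)=\pi^{-1/2}e^{-y^2}$. Let $G(y)=\op{sign}(y)\int_{|y|}^\infty g$, with $\op{sign}(0)=1$. The indicator function of $[0,\infty)$ equals $G(y)+\int_{-\infty}^yg$. Therefore the spectral flow from $\mc{D}_B$ to $\Hs_z$ is
\[
\int_0^1\Tr\left(\mc{V}_\psi\,g(\mc{D}_B+t\mc{V}_\psi)\right)dt+\Tr G(\Hs_z)-\Tr G(\mc{D}_B).
\]
All traces are over $\R$. By \cite{aps}, the spectral flow from $D_{B_0}$ to $D_B$ is $\kappa\cs(B)+\overline{\eta}(D_B)-\overline{\eta}(D_{B_0})$. Here $\kappa\neq0$ is universal, and the reduced eta invariant, which is scale invariant, is given by
\[
\overline{\eta}(D_B)=\Tr G(D_B)+\frac{1}{2\sqrt{\pi}}\int_0^1t^{-1/2}\Tr\left(D_Be^{-tD_B^2}\right)dt.
\]
Adding these, for every configuration we obtain
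\begin{equation}
\label{eqn:formula}
\gr(z)-\kappa\cs(B)=\Theta(z)-\overline{\eta}(D_{B_0}),
\end{equation}
where
\begin{align*}
\Theta(z)={}&\Tr G(\Hs_z)+\int_0^1\Tr\left(\mc{V}_\psi\,g(\mc{D}_B+t\mc{V}_\psi)\right)dt\\
&+\frac{1}{2\sqrt{\pi}}\int_0^1t^{-1/2}\Tr\left(D_Be^{-tD_B^2}\right)dt-\Tr G(\mc{D}^0).
\end{align*}
By Step 2 and \eqref{eqn:formula} in the reference spin-c structure, $\Theta(z_*)$ is independent of $(r,s)$.

{\em Step 5: Locality.\/} We claim that $|\Theta(z_1)-\Theta(z_*)|\le CN$. The last terms cancel. In the first term, replace $G$ by a Schwartz function which agrees with it outside of $[-c_0,c_0]$. By \eqref{eqn:count}, applied with the set $Z_3$, this costs at most $CN$.

Each of the first three terms is now the integral over $Y'$ of a density, obtained from the diagonal of an integral kernel. For bounded configurations these densities are uniformly bounded. For the third term this uses the pointwise estimate $\op{tr}(D_Be^{-tD_B^2})(y,y)=O(t^{1/2})$ of Bismut-Freed \cite[Thm.\ 2.4]{bf}.

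If $y$ has distance $\rho$ from $Z_3$, then $z_1$ and $z_*$ are isomorphic on the ball of radius $\rho$ about $y$. By finite propagation speed \cite{cgt}, their densities at $y$ differ by at most $C(1+\rho)^{-5}$. By \eqref{eqn:nbhd}, the integral of this bound is at most $CN+Cr^{-5/2}\cdot r^{3/2}V\le CN$. This proves the claim.

Finally, $\Phi=\cs$ on solutions. So the lemma follows from Steps 3 and 5 and \eqref{eqn:formula}, with $\Theta_0=\Theta(z_*)-\overline{\eta}(D_{B_0})$.
\end{proof}

\section{Proof of the loop lemma}
\label{sec:loop}

The idea is that continuation around $\Gamma$ induces the identity on Floer homology, so it cannot lower the action by a definite amount. Some care is needed because the cohomology class of the perturbation changes with $r$.

In this section the family, the cover and $\Gamma$ are fixed, and constants may depend on them. We use the transversality, compactness and gluing theorems of Kronheimer-Mrowka for tame perturbations, including the nonexact case \cite[\S\S10--19, 24--26, 29--30]{km}. Since $[f_0]\neq r[\omega_0]$, there are no reducible solutions.

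\begin{proof}[Proof of Lemma~\ref{lem:loop}.]
Let $\mc{B}$ be the space of configurations modulo gauge. A gauge transformation in the class $u\in H^1(Y';\Z)$ changes $\gr$ and $\Phi$ by multiples of $\langle u\cup[f_0]\rangle$, while preserving $\gr-\kappa\Phi$. It changes $\int a\wedge\omega_0$ by a multiple of $\langle u\cup[\omega_0]\rangle$. Let $\widetilde{\mc{B}}\to\mc{B}$ be the cover associated to the subgroup on which both pairings vanish.

{\em Step 1: Perturbation.\/} Call $r$ {\em resonant\/} if $\langle u\cup[f_0]\rangle=r\langle u\cup[\omega_0]\rangle\neq0$ for some $u$. There are countably many such $r$. Add a small generic tame perturbation to $\Phi$, and keep the notation. By the Sard-Smale theorem we can arrange that:
\begin{itemize}
\item over each edge of $\Gamma$, the critical points in $\mc{B}$ form a compact $1$-manifold;
\item the critical points are nondegenerate at the corners, and at the points of the sides where $r$ is resonant.
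\end{itemize}
Call $\tau$ {\em regular\/} if its critical points are nondegenerate. The regular parameters form an open set of full measure.

For regular $\tau$, let $C_k(\tau)$ consist of the formal $\Z/2$ sums of critical points in $\widetilde{\mc{B}}$ of grading $k$, with finitely many terms above each action level. This is a finite dimensional vector space over the Novikov field of the deck transformations which preserve the grading. Counting downward gradient trajectories makes $C_*(\tau)$ a chain complex. It is periodic in $k$, because $c_1(\mathfrak{s})$ is not torsion. Its total dimension over one period is the number of critical points in $\mc{B}$, which is odd. So we can fix a corner $\tau_0$ and an integer $k$ with $H_k(\tau_0)\neq0$.

Here and below, transversality for trajectories requires auxiliary perturbations. We choose these last, vanishing near the critical points, and so small that they do not affect the estimates. Note also that $\Phi$ is bounded on the critical points of any fixed grading, uniformly in $\tau$, by compactness and the gauge invariance of $\gr-\kappa\Phi$.

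{\em Step 2: The variation of $\Phi$.\/} Consider a path $(r(t),s(t))$ in the region bounded by $\Gamma$. Assume that outside of at most three unit time intervals, it is locally constant with values on the sides. Let $z(t)$ solve $\dot z=-r\op{grad}\A_{r,s}(z)$, start at a critical point $x$, and have $e=\int\|\dot z\|^2dt<\infty$. We claim that
\begin{equation}
\label{eqn:drift}
|\Phi(z(t))-\Phi(x)|\le C(1+e).
\end{equation}

Let $\tau$ lie on a side. Its critical set is contained in a finite union of disjoint arcs and circles of the $1$-manifold from Step 1, where the circles lie entirely over $\tau$. The action has zero period on such a circle, and $r$ is not resonant there. So $\Phi$ has zero period on it too. It follows that $\Phi$ has a bounded single-valued branch on a neighborhood of the critical set in $\mc{B}$. By compactness, finitely many such neighborhoods serve for all $\tau$ on the sides.

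By local compactness of trajectories, there is $e_1>0$ such that on a unit interval with constant parameter and $\int\|\dot z\|^2\le e_1$, the trajectory stays in the corresponding neighborhood. Divide $\R$ into unit intervals. All but at most $C(1+e)$ of them are of this kind, and over each run of consecutive such intervals $\Phi$ changes by at most $C$. On the remaining intervals we use $\op{grad}\Phi=-\dot z+rv_s$, which gives $|d\Phi/dt|\le C(1+\|\dot z\|^2)$. This proves \eqref{eqn:drift}.

{\em Step 3: Continuation maps.\/} If the trajectory ends at $y$, then
\begin{equation}
\label{eqn:identity}
\A(y)-\A(x)=\int\left(\dot r\,\partial_r\A+\dot s\,\partial_s\A\right)(z(t))\,dt-\int\frac{\|\dot z\|^2}{r}\,dt.
\end{equation}
The Weitzenb\"ock formula gives $\|f\|_{L^2}\le C(1+\|\dot z\|)$, and so $|\partial_s\A|\le C(1+\|\dot z\|)$. When $r$ varies and the grading of $x$ is fixed, \eqref{eqn:drift} gives $|\partial_r\A|\le C(1+e)$.

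In particular, suppose that the path moves along one edge of $\Gamma$ from $\tau$ to $\tau+\delta$ during the time interval $[0,1]$. For $\delta$ sufficiently small we get
\begin{equation}
\label{eqn:step}
\A(y)-\A(x)\le C\delta-\frac{e}{2R}.
\end{equation}
Thus $e$ is bounded in terms of the drop in action. This is the bound needed for compactness and for the Novikov finiteness condition. So for regular endpoints, counting these trajectories defines a chain map in gradings near $k$.

Partition $\Gamma$ finely by regular parameters, including the corners, and using the same values $r_0<r_1<\cdots<R$ on both sides. Let $U_i$ denote the map on $H_k$ from $r_i$ to $r_{i+1}$ on the side $s<0$. Let $U_i'$ denote the map from $r_{i+1}$ to $r_i$ on the side $s>0$. Let $Q_i$ denote the continuation map from the first side to the second at $r=r_i$. Since this last deformation is exact, $Q_i$ is an isomorphism, and the usual composition laws apply to it.

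The path defining $U_i'Q_{i+1}U_i$ is homotopic to the path defining $Q_i$ through paths as in Step 2 with $\int|\dot r|\le2(r_{i+1}-r_i)$. For a fine partition, \eqref{eqn:identity} gives $\A(y)-\A(x)\le C-e/2R$ throughout this homotopy. So the standard chain homotopy is defined, and $U_i'Q_{i+1}U_i=Q_i$. It follows that the composition of all the short continuation maps around $\Gamma$ is the identity on $H_k(\tau_0)$.

{\em Step 4: The change in action.\/} Let $M(\tau)$ be the maximum of $\partial_\tau\A$ over the critical points of grading $k$. For regular $\tau$ there are such points, by Step 3. On the regular set, $M$ is bounded and continuous.

Fix $\epsilon>0$ and a compact set $\Gamma_\epsilon$ of regular parameters whose complement has measure less than $\epsilon$. Consider a step of length $\delta$ which meets $\Gamma_\epsilon$, and a trajectory starting in grading $k$. There is $e_0>0$, independent of the partition once it is fine, such that if $e\le e_0$ then the trajectory stays close enough to $x$ that $\partial_\tau\A(z(t))\le M(\tau)+\epsilon$. In this case \eqref{eqn:identity} gives
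\[
\A(y)-\A(x)\le\delta\left(M(\tau)+\epsilon\right).
\]
If $e>e_0$, the same inequality follows from \eqref{eqn:step} for small $\delta$. On the steps which miss $\Gamma_\epsilon$ we use \eqref{eqn:step} directly. Hence for a fine partition, one circuit of $\Gamma$ raises the maximal action of a chain by at most $\int_\Gamma M\,d\tau+C\epsilon$.

Now send a cycle representing a nonzero class in $H_k(\tau_0)$ around $\Gamma$ repeatedly. Its class does not change. Its maximal action cannot tend to $-\infty$, because the boundaries form a linear subspace of a finite dimensional space over a complete valued field, and such a subspace is closed. Therefore $\int_\Gamma M\,d\tau+C\epsilon\ge0$. Since $\epsilon$ was arbitrary, $\int_\Gamma M\,d\tau\ge0$.

{\em Step 5: Removing the perturbation.\/} Let the perturbation in Step 1 tend to zero along a sequence. By periodicity we can pass to a subsequence for which $k$ is constant. At each $\tau$, critical points of grading $k$ converge in $\mc{B}$ along subsequences. After applying gauge transformations, the limits are solutions of degree $k$, and the values of $\partial_\tau\A$ converge, since these values are unchanged by gauge transformations which preserve the grading. Thus the functions $M$ are uniformly bounded, and their upper limit is at most $m$ almost everywhere. Fatou's lemma gives $\int_\Gamma m\,d\tau\ge0$.
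\end{proof}

\begin{thebibliography}{99}

\bibitem{criteria} I. Agol, {\em Criteria for virtual fibering\/}, J. Topol. {\bf 1} (2008).

\bibitem{haken} I. Agol, {\em The virtual Haken conjecture\/}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. {\bf 18} (2013).

\bibitem{as} N. Alon and J. Spencer, {\em The probabilistic method\/}, 4th ed., Wiley, 2016.

\bibitem{ap} M. Alves and A. Pirnapasov, {\em Reeb orbits that force topological entropy\/}, arXiv:2004.08106.

\bibitem{aps} M. Atiyah, V. Patodi and I. Singer, {\em Spectral asymmetry and Riemannian geometry III\/}, Math. Proc. Cambridge Philos. Soc. {\bf 79} (1976).

\bibitem{bf} J.-M. Bismut and D. Freed, {\em The analysis of elliptic families II\/}, Comm. Math. Phys. {\bf 107} (1986).

\bibitem{bh} S. Bleiler and C. Hodgson, {\em Spherical space forms and Dehn filling\/}, Topology {\bf 35} (1996).

\bibitem{bowen} R. Bowen, {\em Entropy for group endomorphisms and homogeneous spaces\/}, Trans. Amer. Math. Soc. {\bf 153} (1971).

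\bibitem{bd} J. Brock and N. Dunfield, {\em Norms on the cohomology of hyperbolic 3-manifolds\/}, Invent. Math. {\bf 210} (2017).

\bibitem{cgt} J. Cheeger, M. Gromov and M. Taylor, {\em Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds\/}, J. Differential Geom. {\bf 17} (1982).

\bibitem{cdr} V. Colin, P. Dehornoy and A. Rechtman, {\em On the existence of supporting broken book decompositions for contact forms in dimension 3\/}, Invent. Math. {\bf 231} (2023).

\bibitem{cs} D. Cristofaro-Gardiner and N. Savale, {\em Sub-leading asymptotics of ECH capacities\/}, arXiv:1811.00485.

\bibitem{fn} A. Fomenko and T. Z. Nguyen, {\em Topological classification of integrable nondegenerate Hamiltonians on the isoenergy three-dimensional sphere\/}, Adv. Soviet Math. {\bf 6}, Amer. Math. Soc., 1991.

\bibitem{fv} S. Friedl and S. Vidussi, {\em Minimal genus in 4-manifolds with a free circle action\/}, arXiv:1204.3578.

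\bibitem{gabai} D. Gabai, {\em Foliations and the topology of 3-manifolds\/}, J. Differential Geom. {\bf 18} (1983).

\bibitem{hz} H. Hofer and E. Zehnder, {\em Periodic solutions on hypersurfaces and a result by C. Viterbo\/}, Invent. Math. {\bf 90} (1987).

\bibitem{katok} A. Katok, {\em Lyapunov exponents, entropy and periodic orbits for diffeomorphisms\/}, Publ. Math. IH\'ES {\bf 51} (1980).

\bibitem{kobayashi} T. Kobayashi, {\em Links of homeomorphisms of surfaces and topological entropy\/}, Proc. Japan Acad. Ser. A {\bf 60} (1984).

\bibitem{km} P. Kronheimer and T. Mrowka, {\em Monopoles and three-manifolds\/}, Cambridge University Press, 2007.

\bibitem{kuperberg} G. Kuperberg, {\em A volume-preserving counterexample to the Seifert conjecture\/}, Comment. Math. Helv. {\bf 71} (1996).

\bibitem{ls} Y. Lima and O. Sarig, {\em Symbolic dynamics for three dimensional flows with positive topological entropy\/}, arXiv:1408.3427.

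\bibitem{mt} G. Meng and C. H. Taubes, {\em SW = Milnor torsion\/}, Math. Res. Lett. {\bf 3} (1996).

\bibitem{prasad} R. Prasad, {\em High-dimensional families of holomorphic curves and three-dimensional energy surfaces\/}, arXiv:2405.01106.

\bibitem{struwe} M. Struwe, {\em Existence of periodic solutions of Hamiltonian systems on almost every energy surface\/}, Bol. Soc. Brasil. Mat. {\bf 20} (1990).

\bibitem{tw} C. H. Taubes, {\em The Seiberg-Witten equations and the Weinstein conjecture\/}, Geom. Topol. {\bf 11} (2007).

\bibitem{terg} C. H. Taubes, {\em An observation concerning uniquely ergodic vector fields on 3-manifolds\/}, arXiv:0811.3983.

\bibitem{thurston} W. Thurston, {\em A norm for the homology of 3-manifolds\/}, Mem. Amer. Math. Soc. {\bf 59} (1986).

\bibitem{force} {\em Contact structures that force entropy\/}, arXiv:2612.39685.

\bibitem{seifert} {\em A smooth counterexample to the Hamiltonian Seifert conjecture in dimension four\/}, arXiv:2612.39742.

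\end{thebibliography}

\end{document}
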